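\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
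\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Elimination of magnetic islands in vacuum fields]{Elimination of all magnetic islands\\ in sheared vacuum fields with a prescribed axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every analytic closed curve in~$\RR^3$, knotted or not, is the magnetic axis of a vacuum field with nested analytic flux surfaces and nonvanishing shear. The rotational transform on the axis can be any irrational number. In fact, around each curve there is an open set of vacuum fields whose islands can all be removed from a tube by a curl-free correction that vanishes to high order on the axis. Under a Diophantine condition, this correction can be taken arbitrarily small and the order arbitrarily high. The geometric idea of the proof is that, when there is shear, a complex reparametrization of the field lines makes the resonant covectors null. On the analytic side, this lets us cancel all the resonances at once with harmonic functions, losing an arbitrarily small amount of analyticity.
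\end{abstract}

\maketitle

\section{Introduction}

A stellarator confines a plasma with a magnetic field that is generated by external coils. To a first approximation this is a \emph{vacuum field}, that is, a solution of
\[
\curl B=0\,,\qquad \Div B=0\,,
\]
and one would like its lines to wind on a family of nested tori around a closed curve, the magnetic axis~\cite{Helander}. An axisymmetric vacuum field cannot wind around its axis, so one has to give up the symmetry that would guarantee the existence of these tori. The field lines then obey a Hamiltonian system with one and a half degrees of freedom, and the tori with rational winding number typically break up into chains of islands.

In the early 1980s, Cary~\cite{Cary82,Cary84} and Hanson and Cary~\cite{HC} proposed to remove the islands by adding small vacuum fields that cancel the resonant Fourier components. Variants of this procedure are widely used in the design of stellarators~\cite{Hudson}. They treat finitely many resonances. When the winding number varies from torus to torus, however, the resonant tori are dense, and each correction creates new islands elsewhere. It is natural to ask whether the elimination can ever be carried to completion, and around which magnetic axes.

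In this paper we show that it can be completed around any analytic closed curve, starting from any field in a suitable open set.

\subsection{Flux surfaces without symmetry}

Let $\ga\subset\RR^3$ be an embedded closed curve and $\TT:=\RR/2\pi\ZZ$. We say that $B$ has \emph{nested flux surfaces} around~$\ga$ if there is an analytic embedding
\[
\Xi:\{z\in\CC:|z|^2\leq I_0\}\times\TT\to\RR^3\,,\qquad \Xi(\{0\}\times\TT)=\ga\,,
\]
such that $B$ does not vanish on its image~$\Omega$ and the field lines in~$\Omega$ are the curves
\[
s\mapsto\Xi\big(e^{i\iota(|z|^2)s}z,\,s\big)\,.
\]
The analytic function $\iota:[0,I_0]\to\RR$ is the \emph{rotational transform}, and the field has \emph{shear} if $\iota'$ does not vanish. The transform is determined up to an integer, which is fixed by choosing a framing of~$\ga$. The \emph{on-axis transform} $\iota(0)$ is the rotation number of the linearized flow, so it is defined whenever $\ga$ is a closed field line.

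For a long time, the nonsymmetric vacuum fields with flux surfaces that were available were formal series or closed-line fields in a periodic slab~\cite{SW,WS}. The situation changed after the counterexamples to Grad's conjecture~\cite{Grad} of G\'omez-Serrano, Liehr and Taylor~\cite{GLT} and Landreman~\cite{Landreman}, which carry a current. L\'opez~\cite{Lopez} found an explicit vacuum field with nested flux surfaces and $\iota\equiv-1$. The work closest to ours is that of Sengupta et al.~\cite{Sengupta}, who announced families of vacuum fields given in terms of elliptic functions. Some of them have constant irrational transform and others have shear. Their axes are coordinate curves of systems associated with confocal quadrics.

Less is known when the axis is knotted. Enciso and Peralta-Salas~\cite{EP} constructed Beltrami fields with a set of invariant tori of positive measure in thin tubes of any knot type. There are explicit equilibria whose axes are torus knots~\cite{Issan}, and Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} obtained equilibria with nested surfaces of every knot type, which have finite regularity when the transform is not constant. None of these fields is curl-free, and in the last two works the axis is an output of the construction.

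\subsection{Sheared vacuum fields around any curve}

Given a neighborhood $\cT\subset\CC^3$ of~$\ga$, let $\cH(\cT)$ be the Banach space of vacuum fields that are tangent to~$\ga$ and have a bounded holomorphic extension to~$\cT$, with the supremum norm. Our main result is the following.

\begin{theorem}\label{T.main}
Let $\ga\subset\RR^3$ be an analytic embedded closed curve and let $\iota_*$ be irrational. Then there is a vacuum field with nested flux surfaces around~$\ga$, with shear, and with on-axis transform~$\iota_*$.

More precisely, for each $N\geq2$ there are a complex neighborhood~$\cT$ of~$\ga$, a real tubular neighborhood $\cN\subset\cT$, and an open set $\cU\subset\cH(\cT)$ containing fields of on-axis transform~$\iota_*$, with the following properties:
\begin{enumerate}
\item[(i)] For every $B_0\in\cU$ there is a vacuum field $b$ on~$\cN$, vanishing to order~$N$ on~$\ga$, such that $B_0+b$ has nested flux surfaces with shear around~$\ga$. The solid torus $\Omega$ that they fill contains a neighborhood of~$\ga$ independent of~$B_0$.
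\item[(ii)] If $\iota_*$ is Diophantine and $B_0\in\cU$ has on-axis transform~$\iota_*$, then $b$ can be taken arbitrarily small on~$\cN$ and vanishing to arbitrarily high order on~$\ga$, at the price of making $\Omega$ thinner.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypothesis on~$\ga$ is optimal, because the lines of a vacuum field are analytic. In particular, every knot type contains an analytic solid torus whose harmonic field (the vacuum field tangent to the boundary, which is unique up to a constant factor) is analytically integrable and has twist.
\end{remark}

\begin{remark}
Part~(ii) applies to all sufficiently small perturbations of one such $B_0$ that do not change its linear part along~$\ga$. Within this class, exact integrability imposes no condition at any finite order of the near-axis expansion.
\end{remark}

\begin{remark}
The theorem is local in two ways. The solid tori are thin, and we do not estimate their aspect ratio. Also, the fields in~$\cU$ have nearly circular cross sections and a strong helical sextupole component. We do not claim that the islands of an arbitrary vacuum field can be removed.
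\end{remark}

The main difficulty is not one of small divisors. A harmonic function of poloidal frequency~$m$ decays exponentially in~$m$ towards the axis. On a complex domain that is not exactly adapted to the geometry, the correction needed to cancel a resonant term is therefore exponentially larger than that term, and a Newton scheme would lose a fixed part of the domain at each step. To avoid this, we observe that in flux coordinates $(\theta,s,I)$ the resonant covectors are the multiples of $d\theta-\iota\,ds$. Sliding the coordinates along the field lines by an amount~$\nu$ changes this covector by $\iota'\nu\,dI$. If $\iota'\neq0$, a complex choice of~$\nu$ makes it null for the complexified Euclidean metric. In the new coordinates, each resonant Fourier mode is approximately the restriction of a harmonic function that is no larger than the mode itself.

The other ingredients are classical. We use a KAM iteration with counterterms in the spirit of Moser~\cite{Moser67}; counterterms have been used to produce integrability with twist by Corsi and Kaloshin~\cite{CK}, in the setting of geodesic flows. The corrections are superpositions of Gaussian beams~\cite{Ralston}, which we make exact through a characteristic Cauchy problem of the kind studied by Hamada~\cite{Hamada}.

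Section~\ref{S.outline} derives Theorem~\ref{T.main} from several auxiliary results. These concern an integrable model (Section~\ref{S.model}), the cancellation of resonances (Section~\ref{S.cancel}) and the Newton step (Section~\ref{S.Newton}). An appendix constructs the harmonic functions that we need.

\section{Proof of the main theorem}\label{S.outline}

The argument has three steps. We first approximate a vacuum field in a thin tube by an integrable model. Then we introduce the complex domains on which resonances can be cancelled, and finally we iterate.

\subsection{An integrable model in a thin tube}

After a dilation, $\ga:\TT\to\RR^3$ is parametrized by arc length. It extends to a holomorphic embedding of a strip $|\Im s|\leq\si_\ga\leq1$. Rotating a parallel normal frame at a constant rate, we get periodic positive orthonormal frames $(e_1,e_2,\ga')$ with $e_1'\cdot e_2=-\tau$, where the constant~$\tau$ ranges over a set $\tau_0+\ZZ$. If $\iota_*$ refers to the frame~$\tau_0$, in the frame~$\tau$ it reads
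\[
\iota_0:=\iota_*+\tau-\tau_0\,.
\]

For a small $\la>0$, we write the points near~$\ga$ as $\ga(s)+\la(X_1e_1(s)+X_2e_2(s))$ and set $Z:=X_1+iX_2$, $W:=X_1-iX_2$. With
\[
h:=1-\la\,\ga''\cdot(X_1e_1+X_2e_2)\,,\qquad T:=\pd_s+i\tau(Z\pd_Z-W\pd_W)\,,
\]
the vectors $\la^{-1}\pd_{X_1}$, $\la^{-1}\pd_{X_2}$, $h^{-1}T$ are orthonormal and $\mathrm{vol}=\la^2h\,dX_1\wedge dX_2\wedge ds$. From now on $(Z,W,s)\in\CC^2\times\CC/2\pi\ZZ$ are independent variables. A covector~$\xi$ is \emph{null} if
\begin{equation}\label{E.null}
4\xi_Z\xi_W+\la^2h^{-2}\,\xi(T)^2=0\,.
\end{equation}
This condition also makes sense for $\la=0$. A dagger denotes the action of the conjugation $(Z,W,s)\mapsto(\bar W,\bar Z,\bar s)$ on sets and on holomorphic objects, and those that it fixes are called \emph{real}.

We encode a field $B$ by the 2-form $\om_B:=2\la^{-2}\,i_B\mathrm{vol}$. A \emph{vacuum potential} is a real holomorphic 1-form~$A$ such that $dA=\om_b$ for a vacuum field~$b$. Our model is
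\[
\om^0:=i\,dZ\wedge dW-dH\wedge ds\,,\qquad H:=\tau\big[ZW+\kappa(Z^2+W^2)+a(Z^3+W^3)\big]\,,
\]
with real parameters $\kappa,a$ and $|\tau|\geq1$. We put $\si:=\si_\ga/(1000|\tau|)$ and
\[
\cP(R):=\{|Z|<R,\ |W|<R,\ |\Im s|<2\si\}\,.
\]

\begin{lemma}\label{L.base}
For small $\la$ there is a vacuum field $B_\la$, tangent to~$\ga$, such that $\om_{B_\la}=\om^0+O(\la)$ on $\cP(2)$. Its linearized flow along~$\ga$ is that of the model.
\end{lemma}

The normal forms live on a second copy of this space, with coordinates $(z,w,s)$. Let $I:=zw$. For a real holomorphic function $\iota(I)$, set
\[
\beta_\iota:=i\,dz\wedge dw-\iota\,dI\wedge ds\,,\qquad D:=\pd_s+i\iota\,(z\pd_z-w\pd_w)\,.
\]
Then $D$ spans the kernel of~$\beta_\iota$. Where $z\neq0$ we also use the coordinates $(\theta,s,I)$ given by $z=e^{i\theta}$ and $w=Ie^{-i\theta}$, in which $D=\pd_s+\iota\,\pd_\theta$.

\begin{lemma}\label{L.model}
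Given $\mu>0$, there are $a,\kappa_0>0$ and $\zeta_0\in\CC$, independent of~$\tau$, such that the following holds for $|\kappa|\leq\kappa_0$. There is a real holomorphic map $F^0(z,w,s)=(Z(z,w),W(z,w),s)$ that fixes the axis, is $\mu$-close to the identity for $|z|,|w|<200$, and satisfies $(F^0)^*\om^0=\beta_{\iota^0}$. Here $\iota^0(0)=\tau\sqrt{1-4\kappa^2}$, the number $\iota_1:=(\iota^0)'(0)$ is not zero, and
\begin{equation}\label{E.smallgauge}
\Big|\frac{iZ_w}{z^2Z_z}(z,0)-\zeta_0\Big|\leq\mu\,\Big|\frac{\iota_1}\tau\Big|\qquad\text{for } e^{-4}\leq|z|\leq e^4\,.
\end{equation}
\end{lemma}

Both lemmas are proved in Section~\ref{S.model}. We take $\mu$ to be a sufficiently small absolute multiple of~$\si_\ga$. If $\tau\in\tau_0+\ZZ$ is large and has the appropriate sign, the equation $\tau(\sqrt{1-4\kappa^2}-1)=\iota_*-\tau_0$ has a solution with $|\kappa|\leq\kappa_0$. We fix such $\tau$ and~$\kappa$, so that $\iota^0(0)=\iota_0$.

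\subsection{Null coordinates and cancellation of resonances}

We shall use real constants $\Lambda$, $L\gg1$ and $0<\ep_*\ll1$, which are chosen in this order in Section~\ref{S.cancel}, and we always assume that $\la\leq\ep_*$.

Let $(F,\iota)$ be close to $(F^0,\iota^0)$. For $|\Im\theta|<4$ and small~$I$, we define a function $\zeta(\theta,s,I)$ by requiring that
\[
F_*(d\theta-\iota\,ds-\zeta\,dI)\quad\text{be null.}
\]
In the \emph{model case}, that is, when $\la=0$ and $(F,\iota)=(F^0,\iota^0)$, we take the root for which this covector has no $dW$ component. On $I=0$ one has $dZ=izZ_z\,d\theta+z^{-1}Z_w\,dI$, so this root equals $iZ_w/(z^2Z_z)$. It is simple, and in general we take its continuation, which is a holomorphic function of $\la$, of~$\iota$ and of the 1-jet of~$F$.

The \emph{null coordinates} $(\vt,t,I)=\Gamma(\theta,s,I)$ are defined by
\begin{equation}\label{E.Gamma}
t:=s-\nu-i\Lambda I\,,\qquad \vt:=\theta-\iota\nu-\zeta_0I-i\Lambda\int_0^I\iota\,,\qquad \nu:=\frac{\zeta-\zeta_0}{\iota'}\,.
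\end{equation}
Differentiating, we find that
\begin{equation}\label{E.eta}
\eta:=d\vt-\iota\,dt=d\theta-\iota\,ds-\zeta\,dI\,.
\end{equation}
Hence $F_*\eta$ is null, and $\widetilde D:=\pd_t+\iota\,\pd_\vt$ is proportional to~$D$. In the model case, \eqref{E.smallgauge} gives $|\tau\nu|\leq\mu$ on $I=0$. So $\Gamma$ has an inverse $G^0$ for $|\Im\vt|<3$ and small~$I$, whose restriction to $I=0$ is $O(\mu)$-close to the identity in~$C^1$.

For small $\rho\geq0$ and $\ep>0$, let $\mathfrak d:=\Im\vt-\iota(\Re I)\Im t$ and
\begin{align*}
U(\rho,\ep)&:=\big\{(z,w,s): |z|,|w|<\tfrac12-\rho,\ |I|<\ep,\ |\Im s|<\si-\rho\big\}\,,\\
V(\rho,\ep)&:=\big\{(\vt,t,I): |I|<\ep,\ \rho+L(|\Im t|^2+|\Im I|^2)<\mathfrak d<2-\rho\big\}\,.
\end{align*}
A \emph{chart} with parameters $\rho,\ep\leq\ep_*$ consists of a real holomorphic function~$\iota$ on $|I|<\ep$, a holomorphic map~$G$ on $V=V(\rho,\ep)$, and a real holomorphic map~$F$ on
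\[
\cD(\rho,\ep):=U(\rho,\ep)\cup G(V)\cup G(V)^\dagger\,,
\]
such that $\Gamma\circ G=\mathrm{id}$ and the \emph{deviation}
\[
\|F-F^0\|_{C^{10}}+\|G-G^0\|_{C^{10}}+\|\iota-\iota^0\|_{C^{10}}
\]
is at most~$\ep_*$. A chart can always be restricted by increasing~$\rho$ or decreasing~$\ep$. As $L$ is large and $\ep_*$ is small,
\begin{equation}\label{E.face}
e^{-2.1}<|z|<1.1\,,\qquad |w|<10\ep\,,\qquad |\Im s|<\si/2\qquad\text{on } G(V)\,.
\end{equation}
Given $0<\de\leq\ep/20$, we write $U_j,V_j,\cD_j$ for the sets with parameters $(\rho+j\de,\ep-j\de)$. The constants $c,C>0$ below do not depend on the chart or on $\rho,\ep,\de,\la$.

A \emph{resonance} is a pair $k=(m,n)\in\ZZ^2$ with $m\geq1$ such that $m\,\iota(I_k)+n=0$ for some~$I_k$ in the disk under consideration. Since $\iota$ is real and injective, $I_k$ is unique and real. We denote by~$M$ the least~$m$ among the resonances of the chart. As $\iota_0$ is irrational, $M\to\infty$ when $\ep_*\to0$. A holomorphic 1-form~$\alpha$ is \emph{nonresonant} if the coefficients of
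\[
(G^*\alpha)(\widetilde D)=\sum_{k\in\ZZ^2}\alpha_k(I)\,e^{i(m\vt+nt)}
\]
satisfy $\alpha_k(I_k)=0$ for every resonance. The heart of the paper is the next result, which we prove in Section~\ref{S.cancel}.

\begin{theorem}\label{T.cancel}
Consider a chart and a real holomorphic $1$-form $\alpha$ on~$\cD_0$ with $|\alpha|\leq E$. There is a vacuum potential~$A$ on $\cP(\frac35)\cup F(\cD_2)$, vanishing to order at least $M/2$ on~$\ga$, such that $\alpha+F^*A$ is nonresonant on~$\cD_2$. For all $0\leq\varrho\leq\ep_*$, it satisfies
\[
|A|\leq C\de^{-3}E\,e^{-M\varrho/2}\qquad\text{on }\ \cP(\tfrac35)\cup F\big(\cD(\rho+2\de+\varrho,\ep-2\de)\big)\,.
\]
\end{theorem}

\subsection{The iteration and conclusion of the proof}

Let $\om$ be the 2-form of a vacuum field on $\cP(\frac35)$. A \emph{normal form of~$\om$ with error~$E$} is a chart together with a real holomorphic 1-form~$\alpha$ on $\cD(\rho,\ep)$ such that $|\alpha|\leq E$ and
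\[
F^*\om=\beta_\iota+d\alpha\qquad\text{on } U(\rho,\ep)\,.
\]
In Section~\ref{S.Newton} we deduce from Theorem~\ref{T.cancel} that the error can be made quadratically smaller:

\begin{proposition}\label{P.Newton}
Let $\de\leq\ep/20$ be small enough. Suppose that $\om$ has a normal form with error $E\leq\de^{20}$, whose parameter~$\rho$ and deviation are at most $\ep_*-10\de$, and let $A$ be as in Theorem~\ref{T.cancel}. Then $\om+dA$ has a normal form $(F_+,G_+,\iota_+,\alpha_+)$ with parameters $(\rho+10\de,\ep-10\de)$ and error $\de^{-19}E^2$. The $C^{10}$ distance between the two charts and the supremum of~$|A|$ on $\cP(\frac35)$ are at most $\de^{-19}E$. Moreover, for $0\leq\varrho\leq\ep_*$,
\begin{equation}\label{E.tail}
|F_+^*A|\leq e^{-M\varrho/2}\qquad\text{on the new domain } \cD(\rho+10\de+\varrho,\ep-10\de)\,.
\end{equation}
\end{proposition}

\begin{corollary}\label{C.KAM}
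Let $\ep$ be small enough. Suppose that $\om$ has a normal form with error $\ep^{100}$, whose parameter~$\rho$ and deviation are at most $\ep_*/2$. Then there are a vacuum potential~$A$ on $\cP(\frac35)$ with $|A|\leq\ep^2$, and real holomorphic $F_\infty,\iota_\infty$ within $\ep^2$ of $F,\iota$ in~$C^{10}$, such that
\begin{equation}\label{E.exact}
F_\infty^*(\om+dA)=\beta_{\iota_\infty}\qquad\text{on } U(\rho+\ep/2,\ep/2)\,.
\end{equation}
The form $A$ vanishes on~$\ga$ to order at least $M'/2$, where $M'$ is the least denominator of a rational number within distance $C\ep$ of $\iota(0)$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{P.Newton} successively with $\de_j:=2^{-j}\ep/40$, so that $\sum_{j\geq0}10\de_j=\ep/2$. The errors satisfy $E_j\leq\de_j^{50}$, because $\ep^{100}\leq\de_0^{50}$ and $\de_j^{81}\leq\de_{j+1}^{50}$. Hence the increments of the charts and of the potentials add up to at most $\sum\de_j^{31}\leq\ep^2$, and \eqref{E.exact} holds in the limit. Every resonance that occurs in the process has $|\iota(0)+n/m|\leq C\ep$.
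\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Fix a small $\ep$ and then a much smaller~$\la$. Let $\cT$ be the complex tube $\cP(2)$ and let $\cN$ be the set of real points of $\cP(\frac12)$. We define
\[
\cU:=\Big\{B_0\in\cH(\cT):\ \sup_{\cP(2)}|\om_{B_0}-\om^0|<\ep^{101}\Big\}\,.
\]
This open set contains the field $B_\la$ of Lemma~\ref{L.base}, whose on-axis transform is~$\iota_*$.

Let $B_0\in\cU$. The radial homotopy in $(Z,W)$ gives a real primitive of $\om_{B_0}-\om^0$ of size $C\ep^{101}$. The null coordinates of $(F^0,\iota^0)$ differ from those of the model case by $O(\la)$ on a fixed complex domain, so they have an inverse $G=G^0+O(\la)$. Thus $\om_{B_0}$ has a normal form with parameters $(0,\ep)$, error $\ep^{100}$ and deviation $O(\la)$. Corollary~\ref{C.KAM} yields a vacuum field~$b$, given by $\om_b=dA$. As $\iota_0$ is irrational, $b$ vanishes to order~$N$ on~$\ga$ if $\ep$ is small.

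The map $F_\infty$ is $C^1$-close to the identity, so it embeds the real solid torus $|z|^2\leq\ep/4$. By~\eqref{E.exact}, $B:=B_0+b$ has nested flux surfaces with transform~$\iota_\infty$, and $\iota_\infty'$ is close to $\iota_1\neq0$. To identify the axis, note that the return map of~$B$ on $\{s=0\}$ is $C^1$-close to that of the model, whose fixed point at the origin is nondegenerate because $\iota_0\notin\ZZ$. So it has only one fixed point within distance $C\ep_*$ of the origin. Both $\ga$ and the image of the axis under~$F_\infty$ give such a fixed point, and hence these curves coincide. Since $B$ and~$B_0$ have the same linearization along~$\ga$,
\begin{equation}\label{E.axis}
\iota_\infty(0)\ \text{ is the on-axis transform of } B_0 \text{ in the frame } \tau\,.
\end{equation}
Also, $\Omega$ contains the tube of radius $\la\sqrt\ep/4$. This proves~(i) and, taking $B_0=B_\la$, the first assertion of the theorem.

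For~(ii), we claim that the uncorrected form $\om_{B_0}$ has normal forms that satisfy the hypotheses of Corollary~\ref{C.KAM} with $\ep$ replaced by $\ep_j:=2^{-j}\ep$, for every $j\geq0$. Suppose that we have the $j$th one. The corollary and~\eqref{E.axis}, whose proof applies verbatim, show that $|\iota(0)-\iota_0|\leq\ep_j^2$. The Diophantine condition then gives $M\geq M'\geq c\,\ep_j^{-c}$. Apply Proposition~\ref{P.Newton} with $\de=\ep_j/40$ and $\varrho=\ep_*/(10(j+1)^2)$. Then
\[
F_+^*\om_{B_0}=\beta_{\iota_+}+d(\alpha_+-F_+^*A)\,.
\]
By~\eqref{E.tail}, this is a normal form with parameters $(\rho+10\de+\varrho,\ep_{j+1})$ and error at most
\[
C\ep_j^{181}+\exp\Big(-\frac{c\,\ep_*\,\ep_j^{-c}}{(j+1)^2}\Big)\leq\ep_{j+1}^{100}\,,
\]
for all~$j$, provided that $\ep$ was chosen small enough. The accumulated values of~$\rho$ and of the deviation stay below $\ep_*/2$, so the claim follows. Applied to the $j$th normal form, Corollary~\ref{C.KAM} gives a potential of size $\ep_j^2$ on $\cP(\frac35)$ whose vanishing order tends to infinity with~$j$. We conclude as before.
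\end{proof}

\section{The integrable model: proof of Lemmas~\ref{L.base} and~\ref{L.model}}\label{S.model}

\begin{proof}[Proof of Lemma~\ref{L.base}]
Take $\la=1$ for a moment. By the Cauchy--Kovalevskaya theorem, there are harmonic functions $\Phi_1,\Phi_2,\Phi_3$ near~$\ga$ whose Cauchy data $(\Phi,\pd_{X_2}\Phi)$ on $\{X_2=0\}$ are $(s,0)$, $(0,2X_1)$ and $(0,3X_1^2)$. Their gradients are single-valued. Since $\Delta s=O(|X|)$, the terms of lowest order in~$X$ are
\[
\Phi_1=s+O(|X|^3)\,,\qquad \Phi_j=\Im Z^j+O(|X|^{j+1})\quad(j=2,3)\,.
\]
Set $B_\la:=\nabla(\Phi_1+\tau\kappa\,\Phi_2+\tau a\la^{-1}\Phi_3)$. In the coordinates scaled by~$\la$, this potential is $s+\la^2\varphi+O(\la^3)$, where $\varphi$ is the polynomial $\tau\Im(\kappa Z^2+aZ^3)$. Therefore
\[
B_\la=T+\nabla_X\varphi+O(\la)=\pd_s+iH_W\,\pd_Z-iH_Z\,\pd_W+O(\la)\,,
\]
which gives $\om_{B_\la}=\om^0+O(\la)$. The terms of the potential that are $O(|X|^3)$ do not affect the linearized flow.
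\end{proof}

\begin{proof}[Proof of Lemma~\ref{L.model}]
We first take $a=1$ and recall the isochoric Morse lemma~\cite{Vey}, keeping track of the parameter~$\kappa$. By the Morse lemma, $H/\tau=zw$ in suitable real holomorphic coordinates near the origin, in which the area form is $if\,dz\wedge dw$. Splitting the Taylor series, we write $f=f_0(I)+(z\pd_z-w\pd_w)g$, so that
\[
if\,dz\wedge dw=if_0\,dz\wedge dw+d(ig\,dI)\,.
\]
Moser's path method~\cite{Moser65} removes the last term with a flow that preserves~$I$, and a radial rescaling turns $f_0$ into~$1$. We obtain a real symplectic map~$F_\kappa$ such that $H\circ F_\kappa$ is a function of~$I$. It depends analytically on~$\kappa$ and can be taken tangent to the identity for $\kappa=0$.

For general~$a$, set $F^0(z,w):=a^{-1}F_\kappa(az,aw)$ and let $\iota^0$ be the derivative of $H\circ F^0$ with respect to~$I$. Then $(F^0)^*\om^0=\beta_{\iota^0}$, and the linearized equations give $\iota^0(0)=\tau\sqrt{1-4\kappa^2}$. When $\kappa=0$, the conjugacy equation is
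\[
\iota^0(I)\,(z\pd_z-w\pd_w)Z=\tau(Z+3aW^2)\,.
\]
Its quadratic terms give $Z=z-aw^2+a^2P(z,w)+O(a^3)$, with $P$ a homogeneous cubic polynomial, and by reality $W=w-az^2+O(a^2)$. The coefficient of $z^2w$ then yields $\iota_1=-6a^2\tau$. On $w=0$ we have $Z_z=1+O(a^2)$ and $Z_w=c_0a^2z^2+O(a^3)$, where $c_0$ is the coefficient of $z^2w$ in~$P$. With $\zeta_0:=ic_0a^2$, the left side of~\eqref{E.smallgauge} is $O(a^3)$, while $|\iota_1/\tau|=6a^2$. So all the inequalities hold strictly for $\kappa=0$ and some small~$a$, and they persist for small~$\kappa$.
\end{proof}

\section{Cancellation of resonances: proof of Theorem~\ref{T.cancel}}\label{S.cancel}

Let $\rho':=\rho+\de$ and consider the totally real subset of the boundary of~$V_1$ given by
\[
\Sigma:=\{\Im\vt=\rho',\ \Im t=0,\ I\in\RR,\ |I|<\ep-\de\}\,.
\]
For each resonance $k=(m,n)$ with $|I_k|<\ep-\de$, we identify the torus $\Sigma_k:=\Sigma\cap\{I=I_k\}$ with~$\TT^2$ by means of $(\Re\vt,t)$. We shall attach a harmonic Gaussian beam to each point of~$\Sigma_k$ and then average over the torus. In this section, $o(1)$ stands for quantities that tend to zero with~$\ep_*$, uniformly in everything else. For instance, $\la$, $1/m$ and $\iota_0+n/m$ are $o(1)$.

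\subsection{Gaussian beams}

Let $\hat z(Z)$ be the inverse of $z\mapsto Z(z,0)$, which is close to the identity on $|Z|<100$. Let $K>0$ be a small constant and $l:=\lfloor(1-K)m\rfloor$. Given $y\in\Sigma_k$, put $p=(Z_p,W_p,s_p):=F(G(y))$ and
\[
q_0(Z,s):=\hat z(Z)\exp\frac ml\Big[\frac{in}m\,s+b_1\frac{\hat z(Z)}{\hat z(Z_p)}+b_2\sin(s-s_p)+K\cos(s-s_p)\Big]\,,
\]
with $(b_1,b_2)\in\CC^2$ close to $(K,0)$. Lemma~\ref{L.harmonic} provides a function $q=q_0+O(\la)$, which has null differential and vanishes on~$\ga$, and a harmonic function on $\cP(2)$ of the form
\[
g_y:=\big(q/q(p)\big)^lu=e^{m\Psi_y}u\,,\qquad \Psi_y:=\frac lm\log\frac q{q(p)}\,,\qquad u=1+O(\la)\,.
\]

We choose $b_1,b_2$ so that $d\Psi_y(p)$ equals the null covector $\xi:=(F\circ G)_*(i\eta|_y)$. To see that this is possible, note that $\xi=d\hat z/\hat z-i\iota_0\,ds+o(1)$, and that for $\la=0$
\[
\pd_Z\Psi_y(p)=\Big(\frac lm+b_1\Big)\frac{\hat z'(Z_p)}{\hat z(Z_p)}\,,\qquad \pd_s\Psi_y(p)=\frac{in}m+b_2\,.
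\]
By the implicit function theorem, the $dZ$ and $ds$ components match for some $(b_1,b_2)=(K,0)+o(1)$ that depends holomorphically on $(p,\xi)$. The $dW$ components then match too, because \eqref{E.null} has only one small root~$\xi_W$.

For $y+v\in\overline{V_1}$ with $|\Re v_1|,|\Re v_2|\leq\pi$, set $\psi_y(v):=\Psi_y(F(G(y+v)))$, taking the branch with $\psi_y(0)=0$. By construction,
\begin{equation}\label{E.Taylor}
\psi_y(v)=i\big(v_1-\iota(I_k)v_2\big)+Q_y(v)+O(|v|^3)
\end{equation}
for a quadratic form~$Q_y$. Here Taylor's formula is applied along the broken line through $y$, $y+\Re v$ and $y+v$, which lies in~$\overline{V_1}$. The following lemma says that the beam peaks exactly at~$y$.

\begin{lemma}\label{L.peak}
The constants $\Lambda,K,L,\ep_*$ can be chosen so that
\begin{equation}\label{E.peak}
\Re\psi_y(v)\leq-\tfrac12\big(\mathfrak d(y+v)-\rho'\big)-c\,|\Re v|^2
\end{equation}
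for all such~$v$. Furthermore, $|q/q(p)|\leq\frac34$ on $\cP':=\cP(2)\cap\{|Z|<\frac35\}$.
\end{lemma}

\begin{proof}
The last assertion holds because $|\hat z(Z_p)|$ and the modulus of the exponential factor in~$q_0$ are close to~$1$.

Up to an error that is $o(1)$ in~$C^3$, $\psi_y$ coincides with the corresponding function for the model case, based at the nearby real point~$y^0$ of $\{I=0\}$. This function is
\[
\psi^0(v)=\Theta(y^0+v)-\Theta(y^0)+K\phi(v)\,,
\]
where, with $\varpi:=\hat z(Z)/\hat z(Z_p)$,
\[
\Theta:=\log\hat z(Z)-i\iota_0s\,,\qquad \phi:=\varpi-1-\log\varpi+\cos(s-s_p)-1
\]
are read in the null coordinates of the model.

\emph{Choice of $\Lambda$.} On $I=0$ we have $\Theta=i(\theta-\iota_0s)=i(\vt-\iota_0t)$. At these points, $d\Theta$ and $i\eta$ are combinations of $dZ$ and~$ds$ that agree on the tangent plane of $\{I=0\}$, so they are equal. For $\Lambda=0$ we therefore have $\Theta=i(\vt-\iota_0t)+r(\vt,t)I^2+O(I^3)$ with some periodic function~$r$. By~\eqref{E.Gamma}, for general~$\Lambda$
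\[
\Theta=i(\vt-\iota_0t)+\big(r(\vt,t)-\tfrac12\Lambda\iota_1\big)I^2+O(I^3)\,.
\]
We fix $\Lambda$ so that $\Re r-\frac12\Lambda\iota_1\leq-1$ on the real torus.

\emph{Choice of $K$.} If $v_3=0$, then $\phi=e^{i\tilde v_1}-1-i\tilde v_1+\cos\tilde v_2-1$, where $\tilde v:=(\theta-\theta_p,s-s_p)$ differs from $(v_1,v_2)$ by $O(\mu|v|)$. As a function of~$\tilde v$, this has gradient $O(|\tilde v|)$, and its real part is at most $-2|\tilde v|^2/\pi^2$ on $[-\pi,\pi]^2$. Since $\mu$ is small, there are absolute constants such that
\begin{equation}\label{E.phi}
\Re\phi(v)\leq-c_1|\Re v|^2+C_1|\Im v|^2\qquad\text{if } v_3=0\,.
\end{equation}
For $v\in\RR^3$, the real part of the quadratic term of $\psi^0$ is thus at most
\[
-v_3^2-Kc_1(v_1^2+v_2^2)+CK|v_3||v|\,,
\]
which is negative definite for small~$K$. Next, put $\mathfrak d':=\mathfrak d(y+v)-\rho'\in[0,2]$. By the definition of~$V_1$,
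\begin{equation}\label{E.Im}
|\Im v|^2\leq C_2(\mathfrak d'+L^{-1})\,\mathfrak d'\leq 3C_2\,\mathfrak d'\,,
\end{equation}
with $C_2$ independent of $L\geq1$. We fix $K$ so small that, in addition, $3KC_1C_2\leq\frac14$.

\emph{Choice of $L$.} The real part of the linear term in~\eqref{E.Taylor} is $-\mathfrak d'+O(|\Re v_3||\Im v_2|)$. As $\Re Q_y$ is negative definite on~$\RR^3$, for $|v|\leq r_0$ with $r_0$ small we get
\[
\Re\psi_y(v)\leq-\mathfrak d'-c|\Re v|^2+C|\Im v|^2\,,
\]
with constants independent of $L$ and~$r_0$. Here $\mathfrak d'\leq Cr_0$. By~\eqref{E.Im}, we obtain~\eqref{E.peak} for $|v|\leq r_0$ by fixing $r_0$ small and $L$ large.

\emph{Choice of $\ep_*$.} Finally, let $|v|\geq r_0$. Since $v_3=o(1)$, the estimates \eqref{E.phi} and~\eqref{E.Im} give
\[
\Re\psi_y(v)=\Re\psi^0(v_1,v_2,0)+o(1)\leq-\tfrac34\mathfrak d'-Kc_1|\Re v|^2+o(1)\,.
\]
By~\eqref{E.Im}, $\mathfrak d'+|\Re v|^2\geq cr_0^2$, so the last term is absorbed when $\ep_*$ is small.
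\end{proof}

\subsection{The corrections}

If $g$ is harmonic and $\mathbf e\in\CC^3$ is a constant vector, then $\curl(\nabla g\times\mathbf e)=\nabla(\mathbf e\cdot\nabla g)$ is a complex vacuum field. Let $\cA_y$ be the 1-form dual to the vector field
\[
\frac\la m\,\nabla g_y\times e_1(s_p)\,.
\]
Since $\la\nabla g=g_{X_1}e_1+g_{X_2}e_2+\la h^{-1}(Tg)\,\ga'$, the components of~$\cA_y$ in the coordinates $(Z,W,s)$ are combinations of the first derivatives of $g_y/m$, with holomorphic coefficients that are bounded uniformly in~$\la$. At the point~$p$,
\[
\cA_y=-m^{-1}\pd_{X_2}g_y\,ds+O(\la)=-i\xi_Z\,ds+o(1)\,.
\]
Both $|\xi_Z|$ and $ds((F\circ G)_*\widetilde D)$ are close to~$1$. It follows that
\[
\big((F\circ G)^*\cA_y\big)(\widetilde D)\big|_{y+v}=e^{m\psi_y(v)}\,\chi_y(v)\,,\qquad |\chi_y(0)|\geq\tfrac12\,,
\]
where $\psi_y(v)$ and $\chi_y(v)$ are uniformly bounded in~$C^8$ as functions of $(y,v)$. We define
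\[
A_k:=m\int_{\TT^2}e^{ik\cdot y}\,\frac{\cA_y}{J(y)}\,dy\,,\qquad J(y):=\chi_y(0)\int_{\RR^2}e^{Q_y(v',0)}\,dv'\,.
\]
The Gaussian integral is a constant times the inverse square root of a bounded determinant, so $|J|\geq c$. The form $A_k$ vanishes on~$\ga$ to order at least $l-1\geq m/2$, and Lemma~\ref{L.peak} gives
\begin{equation}\label{E.Ak}
|A_k|\leq Cm\,e^{-m(\mathfrak d-\rho')/2}\ \text{ on } F(G(V_1))\,,\qquad |A_k|\leq Ce^{-m/5}\ \text{ on }\cP'\,.
\end{equation}
By~\eqref{E.face}, the sets $F(U_0)$ and $F(G(V_0)^\dagger)$ lie in a fixed compact subset of~$\cP'$.

For a 1-form $\alpha$, let $R_k(\alpha):=e^{-m\rho'}\alpha_k(I_k)$. This is the $k$th Fourier coefficient of $(G^*\alpha)(\widetilde D)$ on $\Sigma_k\cong\TT^2$. We now show that $A_k$ acts essentially on the resonance~$k$ alone. All sums run over the resonances with $|I_k|<\ep-\de$.

\begin{lemma}\label{L.diagonal}
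One has
\[
|R_k(F^*A_k)-1|+\sum_{k'\neq k}|R_{k'}(F^*A_k)|+\sum_{k'}|R_{k'}(F^*A_k^\dagger)|\leq Cm^{-1/2}\,.
\]
\end{lemma}

\begin{proof}
By~\eqref{E.Ak} and Cauchy's estimates, $(F\circ G)^*A_k^\dagger$ is $O(e^{-m/5})$ in $C^3(\Sigma)$. This takes care of the last sum.

At the point $(x,I)\in\Sigma$, write $((F\circ G)^*A_k)(\widetilde D)=e^{ik\cdot x}f(x,I)$. We substitute $y=x-v'$ and put $v:=(v',I-I_k)\in\RR^3$. As $k\cdot v'=m(v_1-\iota(I_k)v_2)$, we get
\[
f(x,I)=m\int_{[-\pi,\pi]^2}e^{m\mathcal E(x,v)}\,\frac{\chi_{x-v'}(v)}{J(x-v')}\,dv'\,,
\]
where $\mathcal E(x,v):=\psi_{x-v'}(v)-i(v_1-\iota(I_k)v_2)$. By \eqref{E.Taylor} and~\eqref{E.peak},
\[
\Re\mathcal E\leq-c|v|^2\,,\qquad \mathcal E=Q_x(v)+O(|v|^3)\,,\qquad \pd_{v_3}\mathcal E=O(|v|)\,.
\]
The last two estimates can be differentiated four times in~$x$ with $v$ fixed.

Each derivative in~$x$ thus brings down a factor $O(1+m|v|^2)$, which the Gaussian absorbs, and a derivative in~$I$ costs a further factor $O(\sqrt m)$. For $I=I_k$, we can replace $\mathcal E$ by $Q_x(v',0)$, the amplitude by its value at $v=0$, and the square by~$\RR^2$. The error is $O(m^{-1/2})$ in $C^4(\TT^2)$, and the resulting integral is~$1$ by the choice of~$J$. Therefore
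\[
\|f(\cdot,I)-1\|_{C^4(\TT^2)}\leq C\big(m^{-1/2}+m^{1/2}|I-I_k|\big)\,.
\]
Now $R_{k'}(F^*A_k)$ is the Fourier coefficient of $f(\cdot,I_{k'})$ of index $k'-k$. Since $|\iota'|\geq c$ and $n'/m'$ is bounded,
\[
|I_{k'}-I_k|\leq C\Big|\frac{n'}{m'}-\frac nm\Big|=\frac Cm\,\Big|n'-n-\frac{n'}{m'}(m'-m)\Big|\leq\frac{C|k'-k|}m\,.
\]
So $|R_k(F^*A_k)-1|\leq Cm^{-1/2}$, and $|R_{k'}(F^*A_k)|\leq Cm^{-1/2}|k'-k|^{-3}$ for $k'\neq k$. This is summable over~$\ZZ^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.cancel}]
Shifting the torus $\Sigma_k$ towards $\Im\vt=\rho$, we find that $|R_k(\alpha)|\leq CEe^{-m\de}$. There are at most $Cm$ resonances with a given~$m$, so $\sum_k|R_k(\alpha)|\leq C\de^{-2}E$. By Lemma~\ref{L.diagonal}, the real-linear operator
\[
(c_k)_k\mapsto\Big(\sum_k R_{k'}\big(F^*(c_kA_k+\bar c_kA_k^\dagger)\big)\Big)_{k'}
\]
on $\ell^1$ is within $CM^{-1/2}$ of the identity, and this is less than~$\frac12$ when $\ep_*$ is small. Hence it maps some sequence with $\sum|c_k|\leq C\de^{-2}E$ to $(-R_{k'}(\alpha))_{k'}$. Set
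\[
A:=\sum_k\big(c_kA_k+\bar c_kA_k^\dagger\big)\,.
\]
Since $me^{-m(\de+\varrho)/2}\leq C\de^{-1}e^{-M\varrho/2}$, the bounds~\eqref{E.Ak} and their conjugates show that the series converges uniformly on $\cP(\frac35)\cup F(\cD_2)$ and satisfies the stated estimate. Its Fourier coefficients can be computed term by term on $\Im\vt=1$, so $\alpha+F^*A$ is nonresonant.
\end{proof}

\section{The Newton step: proof of Proposition~\ref{P.Newton}}\label{S.Newton}

We need two properties of the domains. First, the $c\de$-neighborhoods of $U_{j+1}$ and $V_{j+1}$ are contained in $U_j$ and~$V_j$. The same holds for~$\cD_j$, because $G$ is bounded in~$C^2$ and its derivative is uniformly invertible. Second, $U_j\cap G(V_j)$ is connected. Indeed, it contains the connected set $G(V_j\cap\{\mathfrak d>1\})$. Any other of its points can be joined to this set by increasing $\Im\vt$, which decreases~$|z|$ and preserves $I$ and the bounds~\eqref{E.face}.

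\begin{lemma}\label{L.cohom}
Let $\alpha$ be a real nonresonant $1$-form on $\cD_2$ with $|\alpha|\leq1$. There are real holomorphic functions $f_0(I)$ on $|I|<\ep-2\de$ and $S$ on~$\cD_3$ such that
\[
(\alpha-f_0\,ds-dS)(D)=0\,,\qquad |f_0|\leq C\,,\qquad |S|\leq C\de^{-3}\,.
\]
\end{lemma}

\begin{proof}
We solve the equation separately on $U$ and on~$V$, and then glue. On~$U_2$ we expand
\[
\alpha(D)=\sum_{k\in\ZZ^2}f_k(I)\,\mathrm e_k\,,
\]
where $\mathrm e_k:=z^me^{ins}$ if $m\geq0$ and $\mathrm e_k:=w^{|m|}e^{ins}$ if $m<0$. This defines~$f_0$. Note that $D\mathrm e_k=i(m\iota+n)\mathrm e_k$. Let $\alpha':=\alpha-f_0\,ds$, with coefficients $\alpha_k'(I)$ on~$V_2$.

Suppose that $m\iota(I)+n=0$, which includes the case $k=0$ with any~$I$. On this level surface of~$I$, the phases $m\vt+nt$ and $m\theta+ns$ differ by a constant, by~\eqref{E.Gamma}. By~\eqref{E.eta}, any holomorphic 1-form $\tilde\alpha$ satisfies there
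\[
\tilde\alpha(\widetilde D)\,d\vt\wedge dt=\eta\wedge\tilde\alpha=\tilde\alpha(D)\,d\theta\wedge ds\,.
\]
The tori $\{\Im\vt=\frac32,\ \Im t=0\}$ and $\{\Im\theta=\frac32,\ \Im s=0\}$ are homotopic within the part of this surface that lies in $U_2\cap\{z\neq0\}$. By Stokes' theorem, the $k$th Fourier coefficients of $\tilde\alpha(\widetilde D)$ and $\tilde\alpha(D)$ on these tori agree up to a nonzero factor.

Taking $\tilde\alpha=\alpha$, we infer that $f_k(I_k)=0$ for each resonance. As $\alpha$ is real, also $f_{-k}(I_k)=0$. Taking $\tilde\alpha=\alpha'$, we then see that $\alpha'_0\equiv0$ and $\alpha'_{\pm k}(I_k)=0$. Hence all the terms of the series
\[
S_U:=\sum_{k\neq0}\frac{f_k(I)\,\mathrm e_k}{i(m\iota+n)}\,,\qquad S_V:=\sum_{k\neq0}\frac{\alpha'_k(I)\,e^{i(m\vt+nt)}}{i(m\iota+n)}
\]
are holomorphic.

To estimate them, let $g$ be holomorphic on a disk of radius $r\leq1$, with $|g|\leq1$, and suppose that it vanishes at the zeros of $m\iota+n$, where $k\neq0$. Then $|g/(m\iota+n)|\leq C/r$ at the center. Indeed, as $\iota'$ is close to~$\iota_1$, either the divisor is at least $cr$ at the center, or it has a zero within distance $r/2$ and the Schwarz lemma applies. On the other hand, Cauchy's estimates give
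\begin{gather*}
\sup_{|I|<\ep-2\de}|f_k|\ \sup_{U_3}|\mathrm e_k|\leq Ce^{-c\de|k|}\,,\\
|\alpha_k'(I)\,e^{i(m\vt+nt)}|\leq Ce^{-c\de|k|}\quad\text{on } V_{5/2}\,.
\end{gather*}
Taking $r=c\de$ and summing over~$k$, we conclude that $S_U$ and $S_V$ are bounded by $C\de^{-3}$ on $U_3$ and~$V_3$. Each of them solves the equation on its domain.

On $V_3\cap\{\mathfrak d>1\}$, the difference $S_V-S_U\circ G$ is annihilated by~$\widetilde D$. As $\iota$ is not constant, its Fourier series shows that it is a function of~$I$, and we subtract this function from~$S_V$. The two solutions now agree on the connected set $U_3\cap G(V_3)$. Since $S_U$ is real, we can extend the solution to $G(V_3)^\dagger$ by conjugation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Newton}]
The form $\alpha+F^*A$ is nonresonant and $O(\de^{-3}E)$ on~$\cD_2$. Let $f_0$ and $S$ be given by Lemma~\ref{L.cohom}, and set
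\[
\hat\alpha:=\alpha+F^*A-f_0\,ds-dS\,,\qquad \iota_+:=\iota-f_0'\,.
\]
Then $\hat\alpha(D)=0$ and $|\hat\alpha|+|f_0'|\leq C\de^{-7}E$ on~$\cD_4$, while
\[
F^*(\om+dA)=\beta_{\iota_+}+d\hat\alpha\qquad\text{on } U_4\,.
\]
Let $Y=Y^z\pd_z+Y^w\pd_w$ be the real vector field for which $i_Y\beta_\iota+\hat\alpha$ has no $dz$ or $dw$ components. This 1-form vanishes on~$D$, so it is zero. As $|Y|\leq C\de^{-7}E$, the flow $\varphi_r$ of~$Y$ maps $\cD_6$ into~$\cD_5$ and $U_6$ into~$U_5$ for $0\leq r\leq1$. Put $F_+:=F\circ\varphi_1$. Cartan's formula gives $F_+^*(\om+dA)=\beta_{\iota_+}+d\alpha_+$ on~$U_6$, with
\[
\alpha_+:=\int_0^1\Big[\varphi_1^*\hat\alpha-\varphi_r^*\hat\alpha+\varphi_r^*\big(f_0'\,Y(I)\,ds\big)\Big]\,dr\,.
\]
This form is defined on all of~$\cD_6$, where Cauchy's estimates give $|\alpha_+|\leq C\de^{-15}E^2$.

It remains to update the null coordinates. The map $\Gamma_+$ associated with $(F_+,\iota_+)$ involves only the first derivatives of $F_+$ and~$\iota_+$, so $\Gamma_+\circ G=\mathrm{id}+O(\de^{-8}E)$ on~$V_7$. Therefore
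\[
G_+:=G\circ(\Gamma_+\circ G)^{-1}
\]
is defined on~$V_8$, where $\Gamma_+\circ G_+=\mathrm{id}$ and $|G_+-G|\leq C\de^{-8}E$.

All these displacements are much smaller than~$\de$. Thus the new set $V(\rho+10\de+\varrho,\ep-10\de)$ lies in the old set $V(\rho+9\de+\varrho,\ep-9\de)$. Likewise, the new domain $\cD(\rho+10\de+\varrho,\ep-10\de)$ and its image under~$\varphi_1$ lie in the old domain $\cD(\rho+7\de+\varrho,\ep-7\de)$. By Cauchy's estimates, the two charts are at distance at most $C\de^{-18}E$ in~$C^{10}$. The bounds for~$A$ follow from Theorem~\ref{T.cancel}, and for small~$\de$ the constants are absorbed by the extra power of~$\de^{-1}$.
\end{proof}

\appendix

\section{Harmonic functions with a null phase}

The following lemma provides exact harmonic functions, with bounds that are uniform in the frequency.

\begin{lemma}\label{L.harmonic}
Let $q_0=e^{i\upsilon s}\tilde q_0(Z,s)$, where $\upsilon\in\RR$ and $|\upsilon|\leq2|\tau|$. Suppose that $\tilde q_0$ is holomorphic and $2\pi$-periodic in~$s$ on $\{|Z|<100,\ |\Im s|<50\si\}$, with $|\tilde q_0-Z|\leq\frac1{10}$. If $\la$ is small, there is a holomorphic function $q=q_0+O(\la)$ with null differential such that $q=q_0$ on $W=0$ and $e^{-i\upsilon s}q$ is periodic. For every integer $l\geq1$ with $l\upsilon\in\ZZ$, there is a holomorphic function~$u$ on $\cP(2)$ such that
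\[
\Delta(q^lu)=0\,,\qquad |u-1|\leq C\la\,.
\]
The constants and the threshold for~$\la$ do not depend on $q_0$ or~$l$. If $\tilde q_0$ depends holomorphically on parameters, so do $q$ and~$u$.
\end{lemma}

\begin{proof}
We work on the universal cover of the strip. For $|Z|<95$, $\pd_Zq_0$ is bounded away from zero. So the small root of~\eqref{E.null} gives an equation
\[
q_W=\la^2\,\mathcal F(\la,Z,W,s,q_Z,q_s)\,,
\]
with $\mathcal F$ holomorphic and bounded near the initial data. Its characteristic system, with time~$W$, has right side $O(\la^2)$. The method of characteristics therefore gives $q=q_0+O(\la^2)$ for $|Z|,|W|<90$ and $|\Im s|<45\si$. By uniqueness and the homogeneity of~\eqref{E.null}, $e^{-i\upsilon s}q$ is periodic.

We take $(q,W,s)$ as coordinates; they cover the region $|q|,|W|<40$, $|\Im s|<40\si$. We have $\la^2\Delta=4\pd_Z\pd_W+O(\la)$, and the coefficient of $\pd_q^2$ vanishes because $dq$ is null. After dividing by the coefficient of $\pd_q\pd_W$, the equation $\Delta g=0$ becomes
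\[
\pd_q\pd_Wg=\la Pg\,,\qquad P=\sum_{j_1\leq1,\ j_1+j_2+j_3\leq2}c_j\,\pd_q^{j_1}\pd_W^{j_2}\pd_s^{j_3}\,,
\]
with uniformly bounded holomorphic coefficients. Denoting by $\pd^{-1}$ the integral from~$0$, we set
\[
u:=\sum_{r\geq0}(\la\mathcal S)^r1\,,\qquad \mathcal Sf:=q^{-l}\,\pd_q^{-1}\pd_W^{-1}P(q^lf)\,.
\]

We prove convergence by majorants at $(0,0,s_0)$, for any real~$s_0$. Let
\[
x:=\frac{q+W}{40}+\frac{s-s_0}{40\si}\,,\qquad \Phi(x):=\frac1{1-2x}\,,
\]
so that $c_j\ll C/(1-x)$. Suppose that $f\ll\Phi$. One has $\Phi\ll\Phi'\ll\Phi''$ and $\Phi^{(r)}/(1-x)\ll2\Phi^{(r)}$.

The operator $q^{-l}\pd_q^{-1}q^l$ sends $q^r$ to $q^{r+1}/(l+r+1)$, so it is majorized by~$\pd_q^{-1}$. Hence the terms of $\mathcal Sf$ with $j_1=0$ are majorized by $C\pd_q^{-1}\pd_W^{-1}\Phi''\ll C\Phi$. The operator $q^{-l}\pd_q^{-1}q^{r'}\pd_q\,q^l$ sends $q^r$ to
\[
\frac{l+r}{l+r+r'}\,q^{r+r'}\,,
\]
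so it is majorized by multiplication by~$q^{r'}$. Hence the terms with $j_1=1$ are majorized by $C\pd_W^{-1}\Phi'\ll C\Phi$.

Thus $\mathcal Sf\ll C\Phi$, with $C$ independent of~$l$. For small~$\la$ the series converges and $u-1\ll C\la\Phi$. This gives the estimate for $|q|,|W|<5$ and $|\Im s|<2\si$, a region that contains $\cP(2)$. Finally, $\mathcal S$ commutes with the deck transformation $(q,s)\mapsto(e^{2\pi i\upsilon}q,s+2\pi)$, so $u$ is single-valued, and so is $q^l$ because $l\upsilon\in\ZZ$. Each step of the construction is holomorphic in the parameters.
\end{proof}

\end{document}
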